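\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Tm}{\mathbb T}
\newcommand{\Rm}{\mathbb R}
\newcommand{\G}{\mathcal G}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Double exponential growth for SQG]{Double exponential small scale creation for the SQG equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the conservative SQG equation and the whole modified SQG family, we construct periodic initial data, bounded in every $C^k$ uniformly in $T$, whose solutions either blow up by time $T$ or develop a gradient of size $e^{cT}$ and second derivatives of size $\exp(e^{cT})$. On the plane, unless some compactly supported smooth solution blows up, we obtain one bounded smooth solution with double exponential growth in infinite time.
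\end{abstract}

\maketitle

\section{Introduction}

The surface quasi-geostrophic (SQG) equation describes the transport of temperature along the boundary of a rapidly rotating stratified fluid. Its mathematical study was started by Constantin, Majda and Tabak \cite{CMT}, who were motivated by its resemblance to the 3D Euler equation. It is the case $\alpha=1/2$ of the family
\begin{equation}\label{msqg}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp(-\Delta)^{-1+\alpha}\omega,\qquad \omega(\cdot,0)=\omega_0,
\end{equation}
whose endpoint $\alpha=0$ is the 2D Euler equation. For $0<\alpha<1$ smooth solutions exist locally in time \cite{CMT,CCCGW}, and it is not known whether they are global. Singularities have been constructed in the presence of a boundary \cite{KRYZ,Zhalf} and, for $\alpha>1/2$, of a force of finite smoothness \cite{CDLM}.

With neither boundary nor force, the known growth rates are modest. Kiselev and Nazarov \cite{KN} showed that small SQG solutions can become arbitrarily large in high Sobolev norms. For the gradient, there are linear lower bounds when $\alpha\le1/2$ \cite{CJ,DEJ}, and the superlinear bound of Denisov \cite{Den1} applies when $\alpha<1/2$; see also \cite{JYZ}. To our knowledge the fastest rate is that of He and Kiselev \cite{HK}. Building on the Euler example of Zlato\v s \cite{Zla}, they found, for each $0<\alpha<1$, smooth periodic solutions that blow up or satisfy
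\begin{equation}\label{hk}
\sup_{t\le T}\|\nabla^2\omega(\cdot,t)\|_{L^\infty}\ge e^{cT}.
\end{equation}
For the Euler equation, Kiselev and \v Sver\'ak \cite{KS} obtained double exponential growth at a boundary. On the torus, Denisov \cite{Den2} reached this rate on an arbitrary interval $[0,T]$, with data that depend on $T$ and approach a discontinuous function. On the plane, Chen and Zhang \cite{CZ} recently reached it for all times, with a solution of infinite energy and unbounded velocity.

Our main result raises the rate in \eqref{hk} by one exponential, and gives the exponential rate already for the gradient.

\begin{theorem}\label{main}
Let $0<\alpha<1$. There are a stationary solution $\omega_*\in C^\infty(\Tm^2)$ of \eqref{msqg} and constants $c,C_k>0$ with the following property. For every large $T$ there is $\omega_0\in C^\infty(\Tm^2)$ with
\begin{equation}\label{close}
\|\omega_0-\omega_*\|_{C^k}\le C_ke^{-cT}\quad\text{for all }k\ge0,
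\end{equation}
whose solution either blows up by time $T$ or satisfies
\begin{align}
\sup_{t\le T}\|\nabla\omega(\cdot,t)\|_{L^\infty}&\ge e^{cT},\label{grad}\\
\sup_{t\le T}\|\nabla^2\omega(\cdot,t)\|_{L^\infty}&\ge\exp(e^{cT}).\label{hess}
\end{align}
The norm in \eqref{hess} can be replaced by $\|\omega\|_{C^{1,\gamma}}$, for any fixed $\gamma\in(0,1]$ with $\gamma>2\alpha-1$.
\end{theorem}

On the plane these solutions can be combined into one.

\begin{theorem}\label{plane}
Let $0<\alpha<1$. Either some solution of \eqref{msqg} with data in $C_c^\infty(\Rm^2)$ blows up in finite time, or there is a global smooth solution on $\Rm^2$ that satisfies \eqref{hess}, and also \eqref{grad} if $\alpha\le1/2$, for all large $T$. For this solution $\omega$, $u$ and all their derivatives are bounded on $\Rm^2\times[0,T]$ for each $T$, and the Biot--Savart integral converges absolutely at infinity.
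\end{theorem}

\noindent\emph{Remark.} The rate $c$ can be made arbitrarily large by the scaling $\lambda\omega(x,\lambda t)$. By \eqref{close}, no a priori estimate in terms of $C^k$ norms of the data can give a bound for $\nabla^2\omega$ that is slower than double exponential.

\smallskip
\noindent\emph{Remark.} As in \cite{HK}, we do not decide whether blow up occurs. Unlike in \cite{HK}, the periodic data depend on $T$, and the single solution of Theorem~\ref{plane} has infinite energy. We do not obtain \eqref{hess} for all $T$ from one periodic or finite energy datum.

\smallskip
We work with solutions that are odd in both variables. In \cite{HK,Zla} the growth comes from a constant lower bound on the strain at the origin. Here the strain itself becomes exponentially large. Our background flow has a saddle at the origin and a second saddle at a point $(p,0)$, and the horizontal axis carries fluid from the second saddle to the first. We add a smoothed copy of the Bahouri--Chemin cross \cite{BC} with exponentially small amplitude $a$. The second saddle squeezes the transition layer between the values $\pm a$ at an exponential rate. As a result the cross becomes sharp near the origin down to a scale $R\ll a^{1/(2\alpha)}$, and creates a strain of order $aR^{-2\alpha}$.

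At such scales the layer is far from passive, and we have no control of its regularity. We estimate its moments instead, by an inequality that is linear in the layer and holds whatever its shape. Two further facts are needed. A degenerate stagnation point prevents the expelled fluid from returning to $(p,0)$, and a finite dimensional correction of the data suppresses the instabilities of the background. The idea of draining area at a saddle comes from \cite{Den1}, and that of increasing the strain by sharpening a cross from \cite{KS,KRYZ}.

\section{Key estimates}

Let $\Tm^2=[-\pi,\pi)^2$, $Q=(0,\pi)^2$, $\nabla^\perp=(-\partial_2,\partial_1)$, $\G=(-\Delta)^{-1+\alpha}$ and $u[f]=\nabla^\perp\G f$. We call a periodic function \emph{odd-odd} if it is odd in $x_1$ and in $x_2$. The equation preserves this symmetry. For such $f$, the component $u_j[f]$ vanishes when $x_j\in\pi\mathbb Z$, so $Q$ is invariant under the flow. From the standard local theory we use continuous dependence on the data, and the fact that a solution stays smooth as long as $\nabla^2\omega$ is bounded. If $\alpha\le1/2$, a bound on $\nabla\omega$ suffices.

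Fix $\zeta\in C^\infty([0,\infty))$ with $\zeta=0$ on $[1,\infty)$ and $\zeta''>0$ on $[0,1)$, and put $k_r(z)=r^{-2\alpha}\zeta(|z|^2/r^2)$. Then $\int_0^\infty k_r(z)\,dr/r$ is a multiple of $|z|^{-2\alpha}$. After normalizing $\zeta$, we have for mean zero $f$
\[
\G f=\int_0^\infty k_r*f\,\frac{dr}r .
\]
Let $u^{<\rho}[f]$ and $u^{>\rho}[f]$ be the contributions of $r<\rho$ and $r>\rho$ to $u[f]$. The value $u^{<\rho}[f](x)$ depends only on $\nabla f$ in the ball $B(x,\rho)$. The scales $r>1$ contribute a smooth periodic kernel. Hence, for $\rho\le1$,
\begin{equation}\label{far}
\|u^{>\rho}[f]\|_{L^\infty}\le C\rho^{-3}\|f\|_{L^1},\qquad
\|\nabla u^{>\rho}[f]\|_{L^\infty}\le C\rho^{-2\alpha}\|f\|_{L^\infty}.
\end{equation}
At a fixed distance from the support of $f$, every derivative of $u[f]$ is bounded by $C\|f\|_{L^1}$. We also use the familiar symmetrization
\begin{equation}\label{sym}
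\int f\,(\nabla^\perp k_r*f)\cdot\nabla\varphi=\frac12\iint f(x)f(y)\,\nabla^\perp k_r(x-y)\cdot(\nabla\varphi(x)-\nabla\varphi(y))\,dx\,dy .
\end{equation}

The strain at the origin is $\Gamma[f]=\partial_1\partial_2\G f(0)$. It has a lower bound of the kind used in \cite{KS,HK}.

\begin{lemma}\label{strain}
If $f$ is smooth, odd-odd and nonnegative in $Q\cap B(0,1)$, then
\[
\Gamma[f]\ge c\int_{Q\cap B(0,1/2)}\frac{y_1y_2}{|y|^{4+2\alpha}}f(y)\,dy-C\|f\|_{L^1}.
\]
\end{lemma}
\begin{proof}
The scales $r>1$ contribute $O(\|f\|_{L^1})$. For $r<1$,
\[
\partial_1\partial_2(k_r*f)(0)=16r^{-4-2\alpha}\int_Qy_1y_2\,\zeta''(|y|^2/r^2)f(y)\,dy .
\]
The integrand is nonnegative. Integrate in $dr/r$ and keep only $|y|<1/2$, $|y|<r<2|y|$.
\end{proof}

The next lemma converts strain into growth of derivatives. The degeneracy condition and the choice of trajectory follow \cite{Zla,HK}.

\begin{lemma}\label{convert}
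Let $\omega$ be a smooth odd-odd solution on $[0,T]$, $T\ge1$, with $\Gamma(t):=\Gamma[\omega(t)]\ge0$. Suppose that $\nabla\omega_0=0$ on $\{x_1=0\}$ and $\omega_0\ge bx_1^3x_2$ on $[0,b]^2$, where $0<b\le1$. Let $\gamma\in(0,1]$, $\gamma>2\alpha-1$, and $B=2+\sup_{t\le T}\|\omega\|_{C^{1,\gamma}}$. Then
\[
\Lambda:=\int_0^T\Gamma(t)\,dt\le C(\alpha,\gamma)\log(BT/b).
\]
\end{lemma}
\begin{proof}
Fix $0<\sigma<\min(1,1+\gamma-2\alpha)$. Then $\|u\|_{C^{1,\sigma}}\le CB$, so
\[
|u_1/x_1+\Gamma|+|u_2/x_2-\Gamma|\le CB|x|^\sigma .
\]
Let $r=cb(BT)^{-1/\sigma}$ with $c$ small, and follow the trajectory starting at $(r,re^{-\Lambda})$. While it stays in $B(0,4r)$, the time integral of the right side is at most $\log2$, and so both coordinates are at most $2r$. Thus it stays there up to time $T$, and $x_1(T)\le2re^{-\Lambda}$. Both $\omega$ and $\nabla\omega$ remain zero on the invariant line $x_1=0$, whence $|\omega|\le B|x_1|^{1+\gamma}$. Comparing the two ends of the trajectory, we get
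\[
br^4e^{-\Lambda}\le B(2re^{-\Lambda})^{1+\gamma}.
\]
So $e^{\gamma\Lambda}\le4B/(br^4)$, which gives the claim.
\end{proof}

We now come to the main estimate. In it, $w$ is the normalized cross and $h=1-w$ is the transition layer. The sign used in part (b) is the one behind the monotonicity of moments found by Iftimie, Sideris and Gamblin \cite{ISG} for the Euler equation.

\begin{proposition}\label{moment}
Let $w$ be smooth and odd-odd with $0\le w\le1$ in $Q$, and let $h=1-w$. Let $\varphi\in C_c^\infty((-1,1)^2)$ and $\rho\le1/4$. Then
\begin{equation}\label{mom}
\int_Qh\,u^{<\rho}[w]\cdot\nabla\varphi\,dx\le\int_Qh\,\mathcal E\,dx,\qquad \mathcal E(x)=\int_0^\rho\mathcal E_r(x)\frac{dr}r,
\end{equation}
where $\mathcal E_r\ge0$ does not depend on $w$. If $\|\cdot\|_x$ denotes the supremum over $B(x,2\rho)$, then the following bounds hold.

{\rm(a)} If $\varphi$ is odd in $x_2$ and $x_1\ge r$, then $\mathcal E_r(x)\le Cr^{1-\alpha}\min(r,x_2)^{1-\alpha}\|\nabla^2\varphi\|_x$. The same is true with the coordinates interchanged.

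{\rm(b)} If $\varphi=f(x_1)$ with $f'\ge0$ throughout $B(x,2\rho)$, then $\mathcal E_r(x)\le Cr^{2-2\alpha}\|f''\|_x$.

{\rm(c)} In all cases, $\mathcal E_r(x)\le Cr^{1-2\alpha}\|\nabla\varphi\|_x$.
\end{proposition}
\begin{proof}
Write $\tilde y=(-y_1,y_2)$ and $\bar y=(y_1,-y_2)$. For $x\in[0,1]^2$ we have $k_r*w(x)=\int_QG(x,y)w(y)\,dy$, where
\[
G(x,y)=k_r(x-y)-k_r(x-\tilde y)-k_r(x-\bar y)+k_r(x+y).
\]
This kernel is symmetric, vanishes on the axes, and vanishes for $x,y\in Q$ with $|x-y|\ge r$. Put
\[
K(x,y)=\nabla_x^\perp G(x,y)\cdot\nabla\varphi(x),\qquad S(x,y)=K(x,y)+K(y,x).
\]
Integration by parts gives $\int_QK(y,x)\,dy=0$. Therefore the contribution of the scale $r$ to the left side of \eqref{mom} equals
\[
\iint_{Q\times Q}h(x)(1-h(y))K(x,y)\,dx\,dy=\iint_{Q\times Q}h(x)\Big(1-\frac{h(y)}2\Big)S(x,y)\,dx\,dy.
\]
Since $0\le h\le1$, we obtain \eqref{mom} with $\mathcal E_r(x)=\int_Q\max(S(x,y),0)\,dy$. The bound (c) is immediate.

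In case (a), the terms with $\tilde y$ and $-y$ vanish, and
\[
S=\nabla^\perp k_r(x-y)\cdot(\nabla\varphi(x)-\nabla\varphi(y))-\nabla^\perp k_r(x-\bar y)\cdot(\nabla\varphi(x)-\nabla\varphi(\bar y)).
\]
Hence $|S|+r|\nabla_xS|\le Cr^{-2\alpha}\sup_{B(x,r)}|\nabla^2\varphi|$. Also $S=0$ when $x_2=0$. It follows that $\mathcal E_r\le Cr^{2-2\alpha}\min(1,x_2/r)\|\nabla^2\varphi\|_x$, which implies (a).

In case (b), let $P(s)=k_r(x_1-y_1,s)-k_r(x_1+y_1,s)$. Then $G=P(x_2-y_2)-P(x_2+y_2)$ and
\[
S=(f'(y_1)-f'(x_1))P'(x_2-y_2)+(f'(x_1)+f'(y_1))P'(x_2+y_2).
\]
Convexity of $\zeta$ gives $P'(s)\le0$ for $s\ge0$, so the second term is nonpositive. The first is at most $Cr^{-2\alpha}\|f''\|_x$.
\end{proof}

The last estimate keeps different parts of the solution apart. We will only know that the perturbation is small in $L^2$, which for $\alpha\ge1/2$ gives no pointwise bound on its velocity. Nevertheless, a small amount of scalar of one sign cannot carry itself across a barrier. The proof combines the mass estimates of Marchioro and Pulvirenti \cite{MP} with a De Giorgi iteration.

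\begin{lemma}\label{barrier}
Let $\omega$ be a smooth odd-odd solution on $[0,t_1]$, and let $T\ge\max(1,t_1)$. Let $\omega_*$ be smooth and odd-odd, and $u_*=u[\omega_*]$. Let $g$ be a smooth function on $\overline Q$, transported by $u$, with $0\le g\le A$. Let $\chi(x,t)$ be smooth with $|\nabla\chi|+|\nabla^2\chi|\le B$, $B\ge1$, and put $Z_t=\{x\in Q:0<\chi<1\}$. Assume that for $t\le t_1$:

{\rm(i)} ${\rm dist}(Z_t,\partial Q)\ge1/B$;

{\rm(ii)} in $Z_t$ we have $\omega_*=0$, $(\partial_t+u_*\cdot\nabla)\chi\le0$, and $\omega=a\pm g$, with a fixed constant $a$ and a fixed sign;

{\rm(iii)} $\|\omega-\omega_*\|_{L^1}+\int_{Q\cap\{\chi>0\}}g\le\eta$, and at $t=0$ we have $g=0$ where $\chi>0$.

If $TB^4\eta^{1-\alpha}\le c(\alpha,A)$, then $g=0$ where $\chi>1/2$, for all $t\le t_1$.
\end{lemma}
\begin{proof}
Define
\[
l_j(t)=\frac{1-2^{-j}}4+\frac t{4T},\qquad r_j=\frac{2^{-j-2}}B,\qquad m_j=\sup_{t\le t_1}\int_{Q\cap\{\chi>l_j\}}g .
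\]
Since $l_j<1/2$, it suffices to show that $m_j\le\eta D^{1-j}$, where $D=\max(16,4^{1/(1-\alpha)})$. This holds for $j=0,1$. Assume it holds up to some $j\ge1$.

Let $x\in Q$ satisfy $l_j\le\chi(x,t)\le l_{j+1}$. For $1\le i\le j$, the ball $B(x,r_i)$ lies in $Z_t\cap\{\chi>l_{i-1}\}$. So the scales $r_{i+1}<r<r_i$ contribute at most $Cr_{i+1}^{-3}m_{i-1}$ to $u(x)$, and $u^{<r_1}[\omega_*](x)=0$. Together with \eqref{far} this gives
\[
|u^{>r_j}[\omega](x)-u_*(x)|\le CB^3\Big(\eta+\sum_{1\le i<j}8^im_{i-1}\Big)\le CB^3\eta\le\frac1{4BT}.
\]
Let $\varphi=\Theta(2^{j+3}(\chi-l_j))$, where $\Theta$ is smooth and nondecreasing, $\Theta=0$ on $(-\infty,0]$ and $\Theta=1$ on $[1,\infty)$. We have shown that $(\partial_t+u^{>r_j}[\omega]\cdot\nabla)\varphi\le0$ in $Q$. By \eqref{sym},
\[
\frac d{dt}\int_Qg\varphi\le\Big|\int_Qg\,u^{<r_j}[g]\cdot\nabla\varphi\Big|
\le C4^jB^2\iint_{(Q\cap\{\chi>l_{j-1}\})^2}\frac{g(x)g(y)}{|x-y|^{2\alpha}}\le C4^jB^2m_{j-1}^{2-\alpha},
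\]
where the last step uses $g\le A$. The integral $\int_Q g\varphi$ is initially zero, so
\[
m_{j+1}\le CTB^2\eta^{1-\alpha}D^4(4D^{\alpha-1})^j\,\eta D^{-j}\le\eta D^{-j}.\qedhere
\]
\end{proof}

\section{The background flow}

Set $d(x)=\sin x_1\sin x_2$. Property (b) below says that fluid on the level $\psi_*=0$ can leave the vicinity of $\partial Q$ only slowly. Property (c) describes the two saddles.

\begin{proposition}\label{steady}
There is a smooth odd-odd stationary solution $\omega_*$, with $\psi_*=\G\omega_*$ and $u_*=\nabla^\perp\psi_*$, such that:

{\rm(a)} $\omega_*\psi_*\ge0$, and $\omega_*=0$ where $|\psi_*|\le s_*$, for some $s_*>0$;

{\rm(b)} $u_*\cdot\nabla d\le C(|\psi_*|+d^2)$ in $Q$;

{\rm(c)} for some $p\in(0,1/4)$, the function $U(x_1)=u_{*,1}(x_1,0)$ satisfies $U<0$ on $(0,p)$, $U(p)=0$ and $U'(0)<0<U'(p)$.
\end{proposition}
\begin{proof}
Let $X$ be the space of odd-odd $L^2$ functions that are also odd under the reflection $\mathcal R(x)=(\pi-x_2,\pi-x_1)$. It has the orthogonal basis
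\[
\sin jx_1\sin kx_2-(-1)^{j+k}\sin kx_1\sin jx_2,\qquad j>k\ge1 .
\]
So $\nu_0=10^{-1+\alpha}$ is a simple eigenvalue of $\G$ on $X$, with eigenfunction
\[
\psi_0=\sin3x_1\sin x_2-\sin x_1\sin3x_2=4d\,\sin(x_2-x_1)\sin(x_1+x_2).
\]
Let $X_o\subset X$ consist of the functions that are odd under $x_1\leftrightarrow x_2$ as well. On $X_o$ the Laplacian is the Dirichlet Laplacian of the triangle $\mathcal T=\{0<x_1<x_2,\ x_1+x_2<\pi\}$, and $\psi_0$ is its first eigenfunction. We modify $\psi_0$ twice.

First we make the scalar vanish near the nodal lines. Fix a smooth odd $f$ with $0\le f(s)\le s$ for $s\ge0$, $f=0$ on $[0,1]$ and $f(s)=s$ for $s\ge2$. Let $f_\delta(s)=\delta f(s/\delta)$. We solve
\[
\nu\psi=\G f_\delta(\psi),\qquad\psi=\psi_0+v,\quad v\in X_o,\quad v\perp\psi_0 .
\]
Put $q=f_\delta(\psi)-\psi$, so that $|q|\le2\delta$, and let $\Pi$ be the projection onto $\psi_0^\perp$. The equation reads
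\[
\nu=\nu_0\big(1+\langle q,\psi_0\rangle/\|\psi_0\|_{L^2}^2\big),\qquad v=(\nu-\G)^{-1}\Pi\G q .
\]
For small $\delta$ the last expression is a continuous compact map of $v$ with values of norm $O(\delta)$. Schauder's theorem gives a solution $(\psi_\delta,\nu_\delta)$, which tends to $(\psi_0,\nu_0)$ in $L^2\times\Rm$ as $\delta\to0$. It is smooth, since $\G$ gains $2-2\alpha$ derivatives.

The operator $\G=c_\alpha\int_0^\infty t^{-\alpha}e^{t\Delta}dt$ preserves positivity on $\mathcal T$. So the negative part of $\psi_\delta$ on $\mathcal T$ obeys $\nu_\delta\psi_\delta^-\le\G\psi_\delta^-$. The measure of $\{\psi_\delta^->0\}$ tends to zero and $\G$ is compact. Hence
\[
\nu_\delta\|\psi_\delta^-\|_{L^2}^2\le\langle\G\psi_\delta^-,\psi_\delta^-\rangle\le o(1)\|\psi_\delta^-\|_{L^2}^2 ,
\]
and $\psi_\delta\ge0$ in $\mathcal T$ for small $\delta$. Every smooth $\phi\in X_o$ vanishes on the zero lines of the four sine factors of $\psi_0$. Dividing by them one at a time, we see that $\phi/\psi_0$ is smooth and bounded by $C\|\phi\|_{C^4}$. Now $e^{10t}e^{t\Delta}f_\delta(\psi_\delta)$ is nonnegative in $\mathcal T$ and converges in $C^4$ to a positive multiple of $\psi_0$ as $t\to\infty$. Consequently
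\begin{equation}\label{hopf}
\psi_\delta=E\psi_0,\qquad E\text{ smooth and strictly positive on }\Tm^2.
\end{equation}

Next we break the symmetry $x_1\leftrightarrow x_2$. The functions $f_\delta'(\psi_\delta)$ are uniformly bounded and tend to $1$ in measure. By compactness of $\G$, the operator
\begin{equation}\label{lin}
(v,\nu')\mapsto\nu_\delta v-\G(f_\delta'(\psi_\delta)v)+\nu'\psi_\delta,\qquad (X\cap\psi_0^\perp)\times\Rm\to X,
\end{equation}
converges in norm to the isomorphism $(v,\nu')\mapsto(\nu_0-\G)v+\nu'\psi_0$. Fix $\delta$ so small that it is invertible. By the Fredholm alternative it remains invertible when $X$ is replaced by $X\cap H^{10}$.

Let $g\in C_c^\infty((0,\infty))$, $0\le g\le1$. Let $N(\psi)$ be the element of $X$ that equals $g(\psi)$ in $Q\cap\{x_1+x_2<\pi\}$. Since $g(\psi)$ vanishes near the sides of this triangle, $N$ is a smooth map on $X\cap H^{10}$. The implicit function theorem gives, for small $\tau$, a curve of solutions of
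\begin{equation}\label{unfold}
\nu\psi=\G\big(f_\delta(\psi)+\tau N(\psi)\big)
\end{equation}
through $(\psi_\delta,\nu_\delta)$. They are again smooth. The derivative at $\tau=0$ satisfies
\[
\nu_\delta\dot\psi+\dot\nu\psi_\delta=\G\big(f'_\delta(\psi_\delta)\dot\psi+N(\psi_\delta)\big),
\]
and $\|\dot\psi\|_{L^2}\le C$ independently of $g$, by invertibility of \eqref{lin}. We have $\partial_1\partial_2\psi_\delta(0)=0$, and $f_\delta'(\psi_\delta)$ vanishes near the origin. So Lemma~\ref{strain} yields
\[
\nu_\delta\,\partial_1\partial_2\dot\psi(0)\ge c\int_{\mathcal T\cap B(0,1/2)}\frac{y_1y_2}{|y|^{4+2\alpha}}\,g(\psi_\delta)\,dy-C,
\]
with constants independent of $g$. The integral tends to infinity as $g$ increases to $1$ on $(0,\infty)$. Fix $g$ for which the right side is positive. Let $\psi_*$ solve \eqref{unfold} for a small $\tau>0$, and let $\omega_*=\nu^{-1}(f_\delta(\psi_*)+\tau N(\psi_*))$. Locally $\omega_*$ is a function of $\psi_*$, so it is stationary, and (a) holds.

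Write $\psi_*=dH$. Then $H$ is smooth, even across each side of $Q$, odd under $\mathcal R$, and $H(0)>0$. By \eqref{hopf}, as $\tau\to0$,
\[
H\to4(\sin^2x_2-\sin^2x_1)E\quad\text{in }C^2 .
\]
On each side of $Q$ the limit vanishes only at the endpoints, where its second derivative along the side is nonzero. So for small $\tau$ the function $H$ has exactly four zeros on $\partial Q$. One is a point $(p,0)$ with $p>0$ small and $\partial_1H(p,0)<0$. The others are $\mathcal R(p,0)$ and the corners $(\pi,0)$ and $(0,\pi)$. As $U=-H(x_1,0)\sin x_1$, we get (c).

Finally, $u_*\cdot\nabla d=d\,b$ with $b=\nabla^\perp H\cdot\nabla d$, so (b) follows from the bound $b\le C(|H|+d)$ on $\overline Q$. By compactness it is enough to check this near the four zeros. We have $b(p,0)=\partial_1H(p,0)\sin p<0$ and $b\circ\mathcal R=b$, which takes care of the first two. Near either of the two corners, let $y_1,y_2$ be the distances to the adjacent sides. Then $d=y_1y_2+O(|y|^4)$, and by symmetry $H=c'(y_1^2-y_2^2)+O(|y|^4)$ with $c'\ne0$. Thus $|H|+d\ge c|y|^2$, while $|b|\le C|y|^2$.
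\end{proof}

We do not know whether $\omega_*$ is stable. It is enough that its unstable modes can be cancelled by a choice of data. We use the Lyapunov--Perron formula together with Brouwer's theorem; topological selection of unstable modes is common in the construction of multi-solitons, see \cite{CMM}. No bound on derivatives of the solution is required. In the rest of this section $\|\cdot\|$ is the $L^2$ norm, and $\Omega=\{\omega_*\ne0\}$.

\begin{proposition}\label{shoot}
For every $\epsilon>0$ there are a finite dimensional space $\mathcal V\subset C_c^\infty(\Omega)$ of odd-odd functions and constants $C,\eta_0>0$ with the following property. Let $T$ be a positive integer, and let $\phi_0$ be smooth and odd-odd with $\|\phi_0\|\le\eta\le\eta_0e^{-\epsilon T}$. Then there is $v\in\mathcal V$ with $\|v\|\le C\eta$ such that the solution with data $\omega_*+\phi_0+v$ either blows up by time $T$ or satisfies
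\[
\|\omega(t)-\omega_*\|\le C\eta e^{\epsilon t},\qquad0\le t\le T.
\]
\end{proposition}
\begin{proof}
We work in the space of odd-odd $L^2$ functions. The perturbation $\phi=\omega-\omega_*$ solves
\[
\partial_t\phi=L\phi-u[\phi]\cdot\nabla\phi,\qquad L=-u_*\cdot\nabla+(\nabla^\perp\omega_*\cdot\nabla)\G .
\]
The operator $K=L+L^*=[\nabla^\perp\omega_*\cdot\nabla,\G]$ has order $2\alpha-2<0$, so it is compact. By the usual energy estimates, $e^{tL}$ is a group of bounded operators on each $H^s$. Both the linear and the nonlinear evolution satisfy
\begin{equation}\label{en}
\frac d{dt}\|\phi\|^2=\langle K\phi,\phi\rangle .
\end{equation}

Let $S=e^L$. By \eqref{en}, $(S^n)^*S^n-I$ is compact for each $n$. So $S$ has essential norm one, and its spectrum in $\{|z|>1\}$ consists of isolated eigenvalues of finite multiplicity. Choose $1<\lambda_1<\lambda<\lambda_2<e^\epsilon$ with no spectrum in $\{\lambda_1\le|z|\le\lambda_2\}$. Let $P$ be the finite rank spectral projection for $\{|z|>\lambda_2\}$, and define
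\[
|\phi|_s^2=\sum_{n\ge0}\lambda_1^{-2n}\|S^n(I-P)\phi\|^2,\qquad|\phi|_u=\sum_{n\ge0}\lambda_2^n\|S^{-n}P\phi\| .
\]
Then $|\cdot|_s+|\cdot|_u$ is equivalent to $\|\cdot\|$, $|S\phi|_s\le\lambda_1|\phi|_s$, and $|S^{-1}\phi|_u\le\lambda_2^{-1}|\phi|_u$. Moreover,
\begin{equation}\label{form}
|\phi|_s^2=c\|\phi\|^2+\langle K_1\phi,\phi\rangle\quad\text{with $K_1$ compact and self-adjoint.}
\end{equation}

Consider a solution that is smooth on $[0,1]$, and let $\xi(t)=\phi(t)-e^{tL}\phi(0)$. By \eqref{en}, $\|\phi(t)\|+\|\xi(t)\|\le C\|\phi(0)\|$. By \eqref{sym}, $\|u[\phi]\cdot\nabla\phi\|_{H^{-4}}\le C\|\phi\|^2$, so Duhamel's formula gives $\|\xi(t)\|_{H^{-4}}\le C\|\phi(0)\|^2$. Hence every fixed compact operator maps $\xi(t)$ to a function of norm $o(\|\phi(0)\|)$, uniformly as $\|\phi(0)\|\to0$. Applying this to $K$ in \eqref{en}, we get $\|\phi(1)\|^2=\|S\phi(0)\|^2+o(\|\phi(0)\|^2)$. Applying it to $K_1$ in \eqref{form} and to $P$, we then get
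\begin{equation}\label{step}
|\phi(1)|_s\le\lambda_1|\phi(0)|_s+o(\|\phi(0)\|),\qquad|\phi(1)-S\phi(0)|_u=o(\|\phi(0)\|).
\end{equation}

The set $\Omega$ is invariant under $u_*$, and $\nabla\omega_*=0$ almost everywhere outside it. So $e^{tL}$ conserves the $L^2(\Omega^c)$ norm. If $z\in{\rm Ran}\,P$, then $S^{-n}z\to0$, and so $z$ vanishes outside $\Omega$. By approximating a basis of ${\rm Ran}\,P$, we find a linear map $\iota$ from ${\rm Ran}\,P$ to odd-odd functions in $C_c^\infty(\Omega)$ with $P\iota z=z$ and $|\iota z|_s\le\frac12|z|_u$. Let $\mathcal V$ be its range. For $z\in{\rm Ran}\,P$ with $|z|_u\le A\eta$, take
\[
\phi(0)=\phi_0+\iota(z-P\phi_0).
\]
Then $P\phi(0)=z$, and $|\phi(0)|_s\le A\eta$ if the constant $A$ is large. If one of these solutions blows up by time $T$, we are done. Otherwise the quantities
\[
\xi_n(z)=P\big(\phi(n+1)-S\phi(n)\big),\qquad0\le n<T,
\]
are continuous in $z$. Let $\kappa=\min(\lambda-\lambda_1,\lambda_2-\lambda)$, and let $\tilde\xi_n$ be the radial retraction of $\xi_n$ to the ball $|\cdot|_u\le\kappa A\eta\lambda^n$. The map $z\mapsto-\sum_{n<T}S^{-n-1}\tilde\xi_n(z)$ sends the ball $|z|_u\le A\eta$ to itself, so it has a fixed point.

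For this $z$ we claim that $|\phi(n)|_s,|\phi(n)|_u\le A\eta\lambda^n$ for all $n\le T$. Suppose that this holds up to some $n<T$. If $\eta_0$ is small, \eqref{step} gives $|\phi(n+1)|_s\le A\eta\lambda^{n+1}$, and $\tilde\xi_m=\xi_m$ for $m\le n$. Therefore
\[
P\phi(n+1)=S^{n+1}z+\sum_{m\le n}S^{n-m}\xi_m=-\sum_{n<m<T}S^{n-m}\tilde\xi_m ,
\]
and $|\phi(n+1)|_u\le\kappa A\eta\lambda^{n+1}/(\lambda_2-\lambda)\le A\eta\lambda^{n+1}$. This proves the claim, and \eqref{en} extends the bound to noninteger times.
\end{proof}

\section{Construction}

\begin{proof}[Proof of Theorem~\ref{main}]
We may take $T$ to be an integer. The parameters are
\begin{equation}\label{par}
\rho=e^{-T/M},\qquad a=T^{-10}\rho^{2\alpha},\qquad\vartheta=\rho^{1+1/\alpha},\qquad\text{so that}\quad a\rho^{1-\alpha}=T^{-10}\vartheta^\alpha .
\end{equation}
The constant $M$ will be fixed in terms of a decay rate $c_0$ that depends only on $\omega_*$ and $\alpha$. Other constants may depend on $M$, and $T$ is taken large last.

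Let $m$ be smooth, odd and nondecreasing, with $m(s)=s$ on $[0,1/2]$ and $m=1$ on $[1,\infty)$. Set
\[
w_0=m(T^5\sin x_1)^3\,m(T^5\sin x_2),\qquad\omega_0=\omega_*+aw_0+v,
\]
where $v$ is given by Proposition~\ref{shoot} with $\epsilon=\alpha/M$, $\phi_0=aw_0$ and $\eta=2\pi a$. Since $\mathcal V$ is finite dimensional, $\|\omega_0-\omega_*\|_{C^k}\le C_kaT^{5k}$, which gives \eqref{close}. For the same reason $|v|\le|\omega_*|$ when $T$ is large. Assume that the solution is smooth on $[0,T]$. Then
\begin{equation}\label{L2}
\|\omega(t)-\omega_*\|_{L^2}\le C\rho^\alpha,\qquad t\le T .
\end{equation}
Write $\omega=\omega^c+aw$, where $\omega^c$ and $w$ are transported by $u$ from $\omega_*+v$ and $w_0$. In $Q$ put $h=1-w\in[0,1]$, and let $\omega^\pm$ be the positive and negative parts of $\omega^c$.

\smallskip
\emph{Location of the supports.} We apply Lemma~\ref{barrier} to $\omega^\pm$ and to $h$, with the barriers
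\[
\chi^\pm=2(1\mp\psi_*/s_*),\qquad\chi^h=T^8\psi_*^2+T^4d^2-1-t/T .
\]
Initially each of the three functions vanishes where its barrier is positive. For $\omega^\pm$ this follows from Proposition~\ref{steady}(a). For $h$ it holds because $|\psi_*|\le Cd$, and $d\le T^{-5}$ on the initial support of $h$. The barriers $\chi^\pm$ are constant along $u_*$, and their zones are $\{s_*/2<\pm\psi_*<s_*\}$. In the zone of $\chi^h$ we have $|\psi_*|\le2T^{-4}$ and $cT^{-4}\le d\le2T^{-2}$. There Proposition~\ref{steady}(b) gives
\[
(\partial_t+u_*\cdot\nabla)\chi^h=2T^4d\,u_*\cdot\nabla d-T^{-1}\le CT^{-2}-T^{-1}\le0 .
\]
Let $[0,t_1]\subset[0,T]$ be the largest interval on which each function vanishes where its barrier exceeds $3/4$. On this interval, in the zone of each function, the other two functions and $\omega_*$ vanish. So the lemma applies with $B=CT^8$ and, by \eqref{L2}, $\eta=C\rho^\alpha$. It improves $3/4$ to $1/2$, and by continuity $t_1=T$. Thus for all $t\le T$,
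\begin{equation}\label{supp}
{\rm supp}\,h\subset\{d\le2T^{-2}\},\qquad{\rm supp}\,\omega^c\subset\{|\psi_*|\ge s_*/2\}.
\end{equation}

Now write $u=V+a\,u^{<\rho}[w]$, so that $V-u_*=u[\omega^c-\omega_*]+a\,u^{>\rho}[w]$. By \eqref{far}, \eqref{L2} and \eqref{supp}, we have $|\nabla(V-u_*)|\le CT^{-10}$ within a fixed distance of $\partial Q$. Since $V_j-u_{*,j}$ vanishes for $x_j=0$,
\begin{equation}\label{V}
|V_j-u_{*,j}|\le CT^{-10}x_j\quad\text{on }{\rm supp}\,h\cap[0,1]^2 .
\end{equation}
For every $\varphi\in C_c^\infty((-1,1)^2)$, Proposition~\ref{moment} gives
\begin{equation}\label{evol}
\frac d{dt}\int_Qh\varphi\le\int_Qh\,(V\cdot\nabla\varphi+a\mathcal E).
\end{equation}
We use this inequality once at each saddle. The test functions involve fixed smooth cutoffs $g$ that are positive on an open interval, vanish outside it, and equal $e^{-K/s}$ near its ends, where $s$ is the distance to the end and $K\ge1$. Considering $s\ge T^{-2}$ and $s<T^{-2}$ separately, we see that such a cutoff satisfies
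\begin{equation}\label{cut}
\sup_{|y'-y|\le2\rho}(|g|+|g'|+|g''|)(y')\le CT^8g(y)+Ce^{-T^2/4}.
\end{equation}
The last term is smaller than any fixed power of $\rho$.

\smallskip
\emph{The saddle at $(p,0)$.} Fix $\ell\in(0,1/4)$ so small that $U>0$ on $(p,p+\ell]$, and that $u_{*,1}/x_1<0<u_{*,2}/x_2$ on $\{0\}\times[0,\ell]$. On $I=(p/4,p+\ell)$ choose a smooth function $\xi$ with $\xi'<0$ to the left of $p$, $\xi'>0$ to the right of $p$, and $\xi=1/{\rm dist}(\cdot,\partial I)$ near the ends. Let $g_1=e^{-K\xi}$ on $I$ and $g_1=0$ elsewhere. Then
\[
Ug_1'-U'g_1=-(K|U\xi'|+U')g_1 .
\]
In a neighborhood of $p$ we have $U'\ge c$, and outside it $|U\xi'|\ge c(1+|\xi'|)$. So we can fix $K$ such that $Ug_1'-U'g_1\le-3c_0(g_1+|g_1'|)$ with some $c_0>0$.

Let $\varphi_1$ be $g_1(x_1)x_2$ times an even cutoff in $x_2$ that equals $1$ on $[0,3/4]$, and let $J_1=\int_Qh\varphi_1$. By \eqref{supp}, only points with $x_2\le CT^{-2}$ contribute to \eqref{evol}. At these points \eqref{V} gives $V_1=U+o(1)$ and $V_2/x_2=-U'+o(1)$ as $T\to\infty$. Hence $V\cdot\nabla\varphi_1\le-2c_0\varphi_1$ there. We will use the elementary bound
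\begin{equation}\label{young}
\vartheta^\alpha s^{1-\alpha}\le s+\vartheta\,\mathbf 1_{\{s<\vartheta\}} .
\end{equation}
Together with Proposition~\ref{moment}(a), \eqref{par} and \eqref{cut}, it gives
\[
a\mathcal E\le CT^{-10}\vartheta^\alpha x_2^{1-\alpha}\big(T^8g_1+e^{-T^2/4}\big)\le CT^{-2}\varphi_1+C\vartheta\,\mathbf 1_{\{x_2<\vartheta\}}+C\vartheta^2 .
\]
Therefore $J_1'\le-c_0J_1+C\vartheta^2$. We take $M=8(1+1/\alpha)/c_0$, so that $e^{-c_0T/4}=\vartheta^2$. Then $J_1\le C\vartheta^2$ for $t\ge T/4$. On $\Sigma=[p/3,p]\times[0,1/2]$ we have $\varphi_1\ge cx_2$. Splitting $\Sigma$ at $x_2=\vartheta$, we find
\begin{equation}\label{thin}
\int_\Sigma h\le C\vartheta,\qquad T/4\le t\le T .
\end{equation}
In particular, at time $T$ there is a point of $\Sigma$ with $x_2\le C\vartheta$ and $h\le1/2$. There $\omega\ge a/2$, while $\omega=0$ on the axis. So $\|\nabla\omega(T)\|_{L^\infty}\ge ca/\vartheta$. This proves \eqref{grad}, because $1+1/\alpha>2\alpha$.

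\smallskip
\emph{The saddle at the origin.} Let $\kappa=(1-\alpha)/2$. Choose a smooth odd $F$ with $F'>0$, $F(s)=s$ on $[0,4]$, and $F(s)=Cs^\kappa$ for large $s$. Then $sF'\ge cF$ for $s\ge0$. Let $\beta$ be an even cutoff, equal to $1$ on $[0,p/2]$ and to $0$ beyond $3p/4$. Let $g_2$ be an even cutoff on $(-\ell,\ell)$ as in \eqref{cut}, equal to $1$ on $[0,\ell/2]$ and nonincreasing on $[0,\ell]$. Define
\[
\varphi_2=F(x_1/\rho)\beta(x_1)g_2(x_2),\qquad J_2=\int_Qh\varphi_2\le C\rho^{-\kappa}.
\]
On ${\rm supp}\,h\cap{\rm supp}\,\varphi_2$ we have $\min(x_1,x_2)\le C/T$. So \eqref{V} gives $V_1\le-cx_1$ on this set, and $V_2\ge0$ at those of its points where $g_2'\ne0$. Consequently
\[
V\cdot\nabla\varphi_2\le-2c_0\varphi_2+C\rho^{-\kappa}\mathbf 1_\Sigma\quad\text{on }{\rm supp}\,h.
\]
Here too the rate is independent of $M$, so we may assume that $c_0$ was chosen small enough for both test functions.

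We estimate $\mathcal E$ in three regions; it vanishes elsewhere. For $r\le x_2$ we always use Proposition~\ref{moment}(a), with the coordinates interchanged. For $x_2<r<\rho$ we use (b) if $x_1\le p/3$, and (c) otherwise.

If $x_1<\rho$, then $F(x_1/\rho)$ is linear on $B(x,2\rho)$, so the bound in (b) is zero. By \eqref{par}, \eqref{cut} and \eqref{young},
\[
a\mathcal E\le CT^{-10}\vartheta^\alpha x_1^{1-\alpha}\rho^{-1}\big(T^8g_2+e^{-T^2/4}\big)\le CT^{-2}\varphi_2+C\frac\vartheta\rho\mathbf 1_{\{x_1<\vartheta\}}+C\vartheta .
\]
If $\rho\le x_1\le p/3$, we use that $|F|+|F'|+|F''|\le CF(s)$ on $[s-2,s+2]$ when $s\ge1$. This gives
\[
a\mathcal E\le Ca\rho^{2-2\alpha}\rho^{-2}F(x_1/\rho)\big(T^8g_2+e^{-T^2/4}\big)\le CT^{-2}\varphi_2+C\vartheta .
\]
If $x\in\Sigma$, then $\|\nabla\varphi_2\|_x+\|\nabla^2\varphi_2\|_x\le C\rho^{-\kappa}$. Since $r^{1-2\alpha}\le r^{1-\alpha}x_2^{-\alpha}$ for $r>x_2$,
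\[
a\mathcal E\le C\rho^{-\kappa}\big(1+(\vartheta/x_2)^\alpha\big).
\]
By \eqref{thin}, the integral of $h$ times the last expression over $\Sigma$ is at most $C\rho^{-\kappa}\vartheta$ for $t\ge T/4$. Altogether, $J_2'\le-c_0J_2+C\rho^{-\kappa}\vartheta$ for these times. As $\vartheta\le\rho^{2+2\kappa}$, we conclude that
\[
J_2(t)\le C\rho^{2+\kappa},\qquad T/2\le t\le T .
\]

\smallskip
\emph{Growth of the strain.} Let $R=\rho^{1+\kappa/4}$. On the square $[R,2R]^2$ we have $\varphi_2\ge R/\rho$. So for $t\ge T/2$,
\[
\int_{[R,2R]^2}h\le C\rho^{3+\kappa}R^{-1}=C\rho^{\kappa/4}R^2\le R^2/2 .
\]
Lemma~\ref{strain} now gives $\Gamma[w]\ge cR^{-2\alpha}$ for $t\ge T/2$, and $\Gamma[w]\ge-C$ for all $t$. By \eqref{L2} and \eqref{supp}, $\Gamma[\omega^c]=-U'(0)+o(1)$. Hence $\Gamma[\omega]>0$ on $[0,T]$, and
\[
\Gamma[\omega(t)]\ge caR^{-2\alpha}=cT^{-10}e^{\alpha\kappa T/(2M)},\qquad T/2\le t\le T .
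\]
Near the axes $\omega_0=aw_0$, so Lemma~\ref{convert} applies with $b=a$. It yields
\[
\log\Big(2+\sup_{t\le T}\|\omega\|_{C^{1,\gamma}}\Big)\ge c_\gamma T^{-9}e^{\alpha\kappa T/(2M)}-CT .
\]
This is the last assertion of the theorem, and the case $\gamma=1$ gives \eqref{hess}.
\end{proof}

We pass to the plane by cutting off the periodic solutions and placing them far apart. This is the scheme of Chen and Zhang \cite{CZ} for the Euler equation; such gluing was used earlier in \cite{BL}.

\begin{proof}[Proof of Theorem~\ref{plane}]
Suppose that all solutions with data in $C_c^\infty(\Rm^2)$ are global. For an integer $s\ge4$ let $Y^s=H^s\cap\dot H^{-1+\alpha}$. Note that $\|u[\phi]\|_{H^{s-1}}\le C\|\phi\|_{Y^s}$.

We first record a stability estimate. Let $W$ be smooth and compactly supported for $0\le t\le T$, with $\|W\|_{C^{s+2}}+\|u[W]\|_{C^{s+2}}\le B$, and let $Z=\partial_tW+u[W]\cdot\nabla W$. If $W+\phi$ is the solution with data $W(0)$, then
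\[
\partial_t\phi+{\rm div}\big(u[W]\phi+u[\phi]W+u[\phi]\phi\big)=-Z,
\]
and therefore
\begin{equation}\label{stab}
\frac d{dt}\|\phi\|_{Y^s}\le C(B+\|\phi\|_{Y^s})\|\phi\|_{Y^s}+\|Z\|_{Y^s}.
\end{equation}
Indeed, the $\dot H^{-1+\alpha}$ part follows by bounding the expression under the divergence in $H^1$. The $H^s$ part is the usual energy estimate, in which the top order term $\int\partial^s\phi\;u^{<1}[\partial^s\phi]\cdot\nabla(W+\phi)$ is bounded by \eqref{sym}. Thus, for fixed $B$ and $T$, $\phi\to0$ in $Y^s$ as $Z\to0$ in $Y^s$, uniformly in time.

Let $\omega_n$ be the periodic solution of Theorem~\ref{main} with $T=n$, and let $u_n$ be its velocity. By \eqref{close}, the lifespans tend to infinity, and $\omega_n\to\omega_*$ in $C^\infty$ on each bounded time interval. Using the continuation criteria in the case of blow up, we find $t_n\le n$ with $t_n\to\infty$ such that $\omega_n$ is smooth on $[0,t_n]$ and $\|\nabla^2\omega_n\|_{L^\infty}$ reaches $\exp(e^{cn})$ on this interval. If $\alpha\le1/2$, we can also arrange that $\|\nabla\omega_n\|_{L^\infty}$ reaches $e^{cn}$.

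Fix $n$. Let $\chi_0\in C_c^\infty(B(0,2))$, with $0\le\chi_0\le1$ and $\chi_0=1$ on $B(0,1)$. For $t\le t_n$ put
\[
\chi(x)=\frac1N\sum_{j=N+1}^{2N}\chi_0(2^{-j}x),\qquad W(x,t)=\chi(x)\,\omega_n(x,\chi(x)t).
\]
If $A=\Phi(\chi)$ with $\Phi$ smooth and $\Phi(0)=0$, then for every $s\ge4$
\begin{equation}\label{slow}
\|\nabla A\|_{H^s}+\|\nabla^3A\|_{L^1}\le C_sN^{-1/2}\|\Phi\|_{C^{s+1}} .
\end{equation}
The velocity symbol $\mu(\xi)=i\xi^\perp|\xi|^{2\alpha-2}$ is Lipschitz on $\{|\xi|\ge1/2\}$. On $\{|\xi|\le1/2\}$, both $\mu$ and $|\xi|^{\alpha-1}$ are square integrable, and for $k\in\mathbb Z^2\setminus\{0\}$ we have $|\hat A(\xi-k)|\le C\|\nabla^3A\|_{L^1}$. So \eqref{slow} implies
\[
\|u[Ae^{ik\cdot x}]-\mu(k)Ae^{ik\cdot x}\|_{H^s}+\|e^{ik\cdot x}\nabla A\|_{Y^s}\le C_s|k|^sN^{-1/2}\|\Phi\|_{C^{s+1}} .
\]
Summing the Fourier series of $\omega_n$, we see that $\tilde u=u[W]-\chi u_n(x,\chi t)$ tends to zero in every $H^s$ as $N\to\infty$. The equation for $\omega_n$ gives
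\[
Z={\rm div}(\tilde uW)+\sum_{k\ne0}e^{ik\cdot x}\,{\rm div}\big(\chi^2\,\widehat{u_n\omega_n}(k,\chi t)\big),
\]
where the mode $k=0$ is absent because $\int_{\Tm^2}u_n\omega_n=0$. Hence $Z\to0$ in every $Y^s$, while $B$ stays bounded. By \eqref{stab}, we can fix $N$ so large that the solution $\theta_n$ with data $W(0)$ satisfies
\[
\|\theta_n-\chi\omega_n(x,\chi t)\|_{C^n}+\|u[\theta_n]-\chi u_n(x,\chi t)\|_{C^n}\le1,\qquad t\le t_n .
\]
Since $\chi=1$ on a period cell, $\theta_n$ inherits the lower bounds for $\omega_n$, up to an additive constant. For every $k$ and $T$, the functions $\theta_n$ and $u[\theta_n]$ are bounded in $C^k$ on $[0,T]$, uniformly in $n$.

Let $R_n\ge1$ be such that ${\rm supp}\,\theta_n(t)\subset B(0,R_n)$ for $t\le n$. Starting from zero, define inductively $\Theta_n$ as the solution with data $\Theta_{n-1}(\cdot,0)+\theta_n(\cdot-z_n,0)$. The residual of $\Theta_{n-1}+\theta_n(\cdot-z_n)$ tends to zero in every $Y^s$ as $|z_n|\to\infty$, uniformly for $t\le n$. By \eqref{stab} we can choose $z_n$ so that
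\[
\sup_{t\le n}\|\Theta_n-\Theta_{n-1}-\theta_n(\cdot-z_n)\|_{Y^{n+4}}\le2^{-n},\qquad|z_n|\ge4|z_{n-1}|+2^nR_n^2,
\]
and so that $\Theta_{n-1}$ vanishes on $B(z_n,|z_n|/2)$ for $t\le n$. These balls are disjoint. Outside the $n$-th ball, the velocity of $\theta_n(\cdot-z_n)$ is $O(2^{-n})$ in every $C^k$ for $t\le n$. Therefore, on each interval $[0,T]$, both $\Theta_n$ and $u[\Theta_n]$ are bounded in every $C^k$, and $\Theta_n$ converges locally in $C^\infty$ to a function $\omega$. All the supports stay within a distance $C(T)$ of $\bigcup_nB(z_n,R_n)$, and $(1+|y|)^{-1-2\alpha}$ is integrable over this neighborhood. So the Biot--Savart integral of $\omega$ converges absolutely at infinity and is the limit of $u[\Theta_n]$. Thus $\omega$ solves \eqref{msqg}.

Finally, for $t\le n$ the function $\omega$ differs from $\theta_n(\cdot-z_n)$ by $O(1)$ in $C^2(B(z_n,R_n))$. Taking $n=\lfloor T\rfloor$ and decreasing $c$, we obtain the asserted bounds for all large $T$.
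\end{proof}

\end{document}
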